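\documentclass[11pt,oneside]{amsart}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}{Problem}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\zerovec}{\mathbf{0}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title[Directed multiway cuts in bounded genus]{The square root phenomenon for directed multiway cuts in graphs with bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the directed multiway cut problem one deletes nodes and arcs of minimum total cost so that none of $t$ given terminals can reach another. For undirected planar graphs, the best possible exponent in the running time is known to be of order $\sqrt t$. We prove that the same holds for planar digraphs, by giving an algorithm that runs in time $t^{O(t)}n^{O(\sqrt t)}$. On a surface of Euler genus $g$ our exponent is $O(\sqrt{(g+1)(g+t)})$, again as in the undirected case, and we obtain extended formulations of the same size. For directed multicuts in planar digraphs we show that the right exponent is $\Theta(\sqrt{rt})$, where $r$ bounds the length of a ladder among the demands. All lower bounds assume the Exponential Time Hypothesis.

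We encode cuts as integer circulations of prescribed homology in the dual graph. The main new step shows that, once a suitable linear term is added to the objective, the homology around the terminals needs to be controlled only modulo a number that is polynomial in $t$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{multiway cut} of a digraph $D$ with a set $T$ of $t$ \emph{terminals} is a set of arcs and non-terminal nodes that meets every directed path between two distinct terminals. More generally, given a set $H$ of ordered pairs of distinct terminals, called \emph{demands}, a \emph{multicut} is such a set that meets every directed $s$--$s'$ path with $(s,s')\in H$. Nodes and arcs have costs in $\Q_{\ge0}\cup\{\infty\}$, and one looks for a cut of minimum cost. We write $n$ for the number of nodes plus the number of arcs. Embeddings are part of the input, and running times omit a factor polynomial in the encoding length of the costs.

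Edge deletion in undirected graphs is well understood. Dahlhaus \emph{et al.}~\cite{DJPSY} proved that the multiway cut problem is NP-hard for $t=3$, and solvable in time $n^{O(t)}$ in planar graphs. Klein and Marx~\cite{KM} improved this to $2^{O(t)}n^{O(\sqrt t)}$, and Marx~\cite{Marx} showed that time $f(t)n^{o(\sqrt t)}$ is impossible under the Exponential Time Hypothesis (ETH). Colin de Verdi\`ere~\cite{CdV} reached the exponent $O(\sqrt{(g+1)(g+t)})$ on surfaces of Euler genus $g$, for arbitrary demands. This is optimal up to a factor $O(\log(g+t))$ under ETH~\cite{CCMM}. Refinements are known for terminals on few faces~\cite{PvL} and for restricted demands~\cite{FHLM}.

In digraphs, the multiway cut problem is NP-hard already for $t=2$~\cite{GVY}. It admits a $2$-approximation~\cite{NZ}, an FPT algorithm in the size of the cut~\cite{CHM}, and an exact algorithm slightly faster than enumeration~\cite{Xiao}. For multicuts in planar digraphs there are polylogarithmic approximations~\cite{KS,CJ}. As far as we know, it has remained open whether the square root in the exponent survives in planar digraphs. The algorithms of~\cite{KM,CdV} rest on an exchange argument, which shows that the dual of an optimal cut crosses a system of shortest paths only a few times. This argument needs a curve to cost the same in both directions. Our main theorem answers the question in the affirmative.

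\begin{thm}\label{thm:main}
A minimum-cost multiway cut of a digraph with $t$ terminals, embedded in an orientable or non-orientable surface of Euler genus $g$, can be computed in time
\[
t^{O(t)}\,n^{O\left(\sqrt{(g+1)(g+t)}\right)}.
\]
\end{thm}

The undirected problem is a special case: subdivide each edge, move its cost to the new node, and replace all edges by pairs of opposite arcs of infinite cost. Hence, under ETH, the exponent is optimal for planar digraphs and optimal up to a logarithmic factor in general.

The method has a polyhedral consequence. Fix the set $W$ of nodes and arcs that may be deleted. The \emph{multiway cut dominant} is $\conv\{\chi^X \mid X\subseteq W \text{ is a multiway cut}\}+\R^W_{\ge0}$. An \emph{extended formulation} of it is a linear system whose solution set projects onto it, and its \emph{size} is the number of inequalities.

\begin{thm}\label{thm:ef}
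In the setting of Theorem~\ref{thm:main}, the multiway cut dominant has an extended formulation of size $t^{O(t)}n^{O(\sqrt{(g+1)(g+t)})}$.
\end{thm}

For general demands, the exponent is governed by the following parameter. A \emph{ladder} of length $r$ is a sequence of demands $(s_1,s'_1),\dots,(s_r,s'_r)$ such that $(s_i,s'_j)\notin H$ whenever $i<j$. Up to complementation, this is a semi-ladder in the sense of~\cite{FPST}. The \emph{ladder number} of $H$ is the maximum length of a ladder. Since $s_1,\dots,s_r$ are distinct, it is at most $t$. For the multiway cut problem it equals $2$.

\begin{thm}\label{thm:ladder}
If $D$ is embedded in a surface of Euler genus $g$ and $H$ has ladder number $r$, then a minimum-cost multicut can be computed in time $t^{O((g+1)t^2)}\,n^{O(gr+\sqrt{(g+1)rt})}$. In particular, the exponent is $O(\sqrt{rt})$ for planar digraphs.
\end{thm}

\begin{thm}\label{thm:lower}
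Assume ETH. There are constants $\alpha>0$ and $r_0$ such that, for all fixed integers $r_0\le r\le t$, no algorithm running in time $O(n^{\alpha\sqrt{rt}})$ finds a minimum-cost multicut in all planar instances with at most $t$ terminals and ladder number at most $r$.
\end{thm}

Theorem~\ref{thm:lower} concerns the worst demands of a given ladder number, and some demands with long ladders are easier. A \emph{linear cut} for a ranking $b:T\to[t]$ is a multicut for $H=\{(s,s')\mid b(s)>b(s')\}$, see for instance~\cite{BCKM}. A \emph{symmetric multicut}~\cite{KPRT} is a set whose removal leaves the two terminals of each given pair in different strong components.

\begin{thm}\label{thm:linear}
Minimum-cost linear cuts and minimum-cost symmetric multicuts can be computed within the time bound of Theorem~\ref{thm:main}.
\end{thm}

Our starting point is the approach of Conforti, Fiorini, Huynh, Joret and Weltge~\cite{CFHJW} to stable sets in embedded graphs. They discard the $0/1$ bounds on the node variables, so that solutions become integer circulations in the dual graph with prescribed homology, and they assemble an optimal circulation from pieces in a cover graph. Overlaps between the pieces do no harm. Homology had been used before for minimum cuts and flows with two terminals~\cite{CEN,EN}, whereas~\cite{CdV} turns to homotopy for the multicommodity case.

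Applied to directed cuts, this approach requires an integer homology coordinate for each terminal, so the cover has $n^{\Theta(t)}$ sheets. Reducing these coordinates modulo a small number is unsound, as a residue does not tell in which direction two terminals have been separated. We show that a linear penalty, computed from ordinary minimum cuts, pays for every such error (Proposition~\ref{prop:round}). This is the main new ingredient. It is similar in spirit to Gomory's group relaxation~\cite{Gomory}.

\subsection*{Organization of the paper}

Section~\ref{sec:basics} collects the facts on embedded graphs that we use. Section~\ref{sec:overview} presents the algorithm as a chain of reductions and states the intermediate results. These are proved in Sections~\ref{sec:standard}--\ref{sec:cover}, at the end of which we deduce Theorems~\ref{thm:main}, \ref{thm:ladder} and~\ref{thm:linear}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower} and Theorem~\ref{thm:ef} in Section~\ref{sec:ef}.

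\section{Basics on triangulations and potentials}\label{sec:basics}

For background on embeddings see~\cite{MT}. By a \emph{triangulation} we mean a connected loopless multigraph $G=(V,E)$, cellularly embedded in a surface, in which each face is bounded by three distinct edges and each edge lies on two distinct faces. If $F$ is the set of faces and $g$ the Euler genus, then $|V|-|E|+|F|=2-g$.

For $F'\subseteq F$, let $\partial F'$ be the set of edges that lie on exactly one face of $F'$. It is the sum modulo $2$ of the triangles in $F'$, and so it meets every cut of $G$ in an even number of edges. For a spanning forest $K$ of $G$, let $K^*$ be the subgraph of the dual graph with node set $F$ that consists of the duals of the edges outside $K$.

\begin{lem}\label{lem:cotree}
If $K$ has $h$ components, then $K^*$ is connected and has $|F|+g+h-2$ edges.
\end{lem}

\begin{proof}
If $\emptyset\ne F'\subsetneq F$, then $\partial F'$ is non-empty and has even degrees, so it is not contained in $K$. Thus $K^*$ is connected. It has $|E|-|V|+h$ edges, and Euler's formula gives the claim.
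\end{proof}

Every edge of $G$ will carry a reference direction. Let $\Gamma$ be an abelian group and $y:E\to\Gamma$. For a walk $P$, let $\omega_P(y)$ be the sum of $y$ over the forward edges of $P$ minus the sum over its backward edges. For a face $f$, we write $\omega_f(y)$ for this quantity along a fixed traversal of its boundary. The equation $\omega_f(y)=0$ is flow conservation at the dual node $f$, where the dual graph is bidirected if the surface is non-orientable. A \emph{potential} for $y$ is a map $x:V\to\Gamma$ with $y(e)=x(v)-x(u)$ for all edges $e=(u,v)$. The next lemma is the usual tree--cotree argument~\cite{Eppstein}.

\begin{lem}\label{lem:potential}
One can compute in polynomial time cycles $C_1,\dots,C_g$ of $G$ with the following property. For every abelian group $\Gamma$, a map $y:E\to\Gamma$ has a potential if and only if $\omega_f(y)=0$ for all $f\in F$ and $\omega_{C_j}(y)=0$ for all $j\in[g]$.
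\end{lem}

\begin{proof}
Take a spanning tree $K$ of $G$ and a spanning tree $K'$ of $K^*$. By Lemma~\ref{lem:cotree}, exactly $g$ edges belong to neither. Let $C_1,\dots,C_g$ be their fundamental cycles with respect to $K$.

Necessity is clear. For sufficiency, subtract a map that has a potential so that $y$ vanishes on $K$. Then $y$ vanishes on the $g$ leftover edges, so its support lies in $K'$. If the support were non-empty, some face $f$ would be incident to exactly one of its edges, contradicting $\omega_f(y)=0$.
\end{proof}

We also use the separator theorem for surfaces, in the following form.

\begin{thm}[\cite{GHT,DMW}]\label{thm:tw}
Every graph with $N$ nodes that embeds in a surface of Euler genus $g$ has treewidth $O(\sqrt{(g+1)N})$.
\end{thm}

\section{Outline of the algorithm}\label{sec:overview}

All our algorithmic results concern the following problem.

\begin{prob}\label{prob:cut}
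Given a digraph $D$ embedded in a surface of Euler genus $g$, costs $c$, terminals $T$ and demands $H$, compute a multicut of minimum cost.
\end{prob}

\begin{defn}
Let $W$ be the set of nodes of finite cost, where terminals count as having infinite cost. An instance is \emph{standard} if $H\neq\emptyset$, the digraph $D$ is weakly connected, loopless and cellularly embedded, all arcs have infinite cost, no arc has both ends in $W$, and $W$ is a multicut.
\end{defn}

In Section~\ref{sec:standard} we reduce to standard instances, and we extend $D$ to a triangulation $G=(V,E)$ with $O(n)$ edges in which $W$ is a stable set. The arcs of $D$ keep their directions in $G$. The other edges of $G$ serve only for bookkeeping, and directed paths are always taken in $D$.

Next, we certify multicuts by labels that do not decrease along the surviving arcs. Vectors are compared coordinatewise.

\begin{defn}
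Let $d,B\in[t]$. A \emph{profile} is a map $b:T\to\{0,\dots,B\}^d$ with $b(s)\not\le b(s')$ for all $(s,s')\in H$. A \emph{$b$-labeling} is a pair $(X,x)$, where $X\subseteq W$ and $x:V\to\{0,\dots,B\}^d$ agrees with $b$ on $T$ and satisfies $x(u)\le x(v)$ for every arc $(u,v)$ of $D-X$.

An edge $uv$ of $G$ is \emph{active} if it has an end in $X$ or $x(u)\ne x(v)$. The \emph{distance} $\dist(u,v)$ is the least number of active edges on a $u$--$v$ path in $G$. For integers $h,\rho\ge1$, the labeling is \emph{$(h,\rho)$-shallow} if there are at most $h$ nodes such that every node is within distance $\rho$ of one of them.
\end{defn}

\begin{prop}\label{prop:label}
Let $X\subseteq W$ be an inclusion-wise minimal multicut of a standard instance. Then there is an $(h,\rho)$-shallow $b$-labeling $(X,x)$ with the following parameters.
\begin{enumerate}[(i)]
\item For multiway cuts with $T=\{s_1,\dots,s_t\}$: $d=2$, $B=t$, $b(s_j)=(j,t-j)$, and $(h,\rho)=(t,3)$.
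\item For linear cuts: $d=1$, $B=t$, $b$ is the given ranking, and $(h,\rho)=(t,2)$.
\item For demands with ladder number $r$: $d=t$, $B=1$, $b$ is some profile, and $(h,\rho)=(\lfloor12t/r\rfloor,8r)$.
\end{enumerate}
\end{prop}

This is proved in Section~\ref{sec:label}. It leaves us with the following task, in which nothing is required if no shallow labeling exists.

\begin{prob}\label{prob:label}
Given a standard instance, a profile $b$ and integers $h,\rho$, compute a multicut whose cost is at most $c(X)$ for every $(h,\rho)$-shallow $b$-labeling $(X,x)$.
\end{prob}

We now move to the edges. An \emph{edge vector} is a map $y=(y_0,y_1,\dots,y_d):E\to\Z^{1+d}$, and we put $y_\Sigma:=y_1+\dots+y_d$. The edge vector of a labeling $(X,x)$ is given by
\[
y(e):=\bigl(\chi^X(v)-\chi^X(u),\ x(v)-x(u)\bigr)\qquad\text{for } e=(u,v)\in E.
\]
Its support is the set of active edges. Let $C_1,\dots,C_g$ be as in Lemma~\ref{lem:potential}. Fix a terminal $s_0$ and, for each $s\in T$, a path $P_s$ from $s_0$ to $s$ in $G$. Set
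\[
L:=dB\qquad\text{and}\qquad m:=8Lt^2.
\]

\begin{defn}
An edge vector $y$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $y_0(e)\ge0$ if the head of $e$ is in $W$, $y_0(e)\le0$ if the tail of $e$ is in $W$, and $y_0(e)=0$ for all other edges $e$;
\item[(A2)] $y_i(e)\ge-B\,|y_0(e)|$ for all arcs $e$ of $D$ and all $i\in[d]$.
\end{enumerate}
It is \emph{feasible} if moreover
\begin{enumerate}
\item[(F1)] $\omega_f(y)=\zerovec$ for all $f\in F$;
\item[(F2)] $\omega_{C_j}(y_\Sigma)=0$ for all $j\in[g]$;
\item[(F3)] $\omega_{C_j}(y_i)\equiv0$ and $\omega_{P_s}(y_i)\equiv b_i(s)-b_i(s_0) \pmod m$ for all $i\in[d]$, $j\in[g]$, $s\in T$.
\end{enumerate}
\end{defn}

By (A1), $|y_0(e)|$ is additive on admissible vectors. Hence sums of admissible vectors are admissible, which is what we gain by discarding the bounds on the labels.

For $v\in W$, fix an edge $e_v$ at $v$. Let $\mu_v(y):=y_0(e_v)$ if $v$ is the head of $e_v$, and $\mu_v(y):=-y_0(e_v)$ otherwise. This counts how often $v$ is paid for. For $s\in T$, let $|b(s)|\in\{0,\dots,L\}$ be the sum of the coordinates of $b(s)$, and let
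\[
q_s(y):=\frac{|b(s_0)|+\omega_{P_s}(y_\Sigma)-|b(s)|}{m}.
\]
If $y$ is feasible, then $q_s(y)$ is an integer, which measures the error at $s$ that (F3) fails to see. For each demand $(s,s')$, a maximum flow computation gives a cheapest set $Z(s,s')\subseteq W$ meeting all directed $s$--$s'$ paths. Denote its cost by $\lambda(s,s')$. Our objective is the affine function
\begin{equation}\label{eq:gamma}
\gamma(y):=\sum_{v\in W}c(v)\,\mu_v(y)+\sum_{(s,s')\in H}\lambda(s,s')\bigl(q_{s'}(y)-q_s(y)\bigr).
\end{equation}

The edge vector $y^*$ of a $b$-labeling $(X,x)$ is feasible and satisfies $\mu(y^*)=\chi^X$ and $q_s(y^*)=0$ for all $s$. Thus $\gamma(y^*)=c(X)$. Section~\ref{sec:round} provides a converse.

\begin{prop}\label{prop:round}
Given a feasible edge vector $y$, one can compute in polynomial time a multicut of cost at most $\gamma(y)$.
\end{prop}

Therefore Problem~\ref{prob:label} reduces to the following.

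\begin{prob}\label{prob:circ}
Given the input of Problem~\ref{prob:label}, compute a feasible edge vector $y$ such that $\gamma(y)\le\gamma(y^*)$ for the edge vector $y^*$ of every $(h,\rho)$-shallow $b$-labeling.
\end{prob}

In Section~\ref{sec:decomp} we show that $y^*$ can be built up from single edges so that each partial sum violates flow conservation at few faces. In Section~\ref{sec:cover} this leads to our last intermediate result.

\begin{prop}\label{prop:solve}
Let $\kappa:=\rho\sqrt{(g+1)(g+h)}$. Problem~\ref{prob:circ} can be solved in time
\begin{equation}\label{eq:time}
t^{O(d(g+t))}\,(B+1)^{O(d\kappa)}\,n^{O(\kappa)}.
\end{equation}
\end{prop}

\section{Standard instances}\label{sec:standard}

We bring an instance of Problem~\ref{prob:cut} into standard form in three steps.

\begin{ass}
There is a multicut of finite cost.
\end{ass}

To test this, delete all nodes and arcs of finite cost. $\diamond$

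\begin{ass}
$D$ is loopless, weakly connected and cellularly embedded, and $H\ne\emptyset$.
\end{ass}

Loops are irrelevant, and the weak components can be treated separately. Restricting $H$ to a component does not increase the ladder number, and it keeps multiway cut and linear cut instances of the same kind. Components without demands are discarded, so $t\ge2$. The rotation system and signature of a component define a cellular embedding of Euler genus at most $g$, see~\cite{MT}. $\diamond$

\begin{ass}
All arcs have infinite cost, and no arc has both ends in $W$.
\end{ass}

Replace each arc by a directed path with three inner nodes. The middle node receives the cost of the arc. The other two nodes and the four arcs receive infinite cost. $\diamond$

\medskip

To obtain $G$, insert a new node in each face of $D$ and join it to every corner of that face, directing the new edges arbitrarily. All facial walks of $D$ have length at least two, so $G$ is a triangulation. The new nodes are not in $W$, so $W$ is stable in $G$.

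\section{From cuts to shallow labelings}\label{sec:label}

In this section we prove Proposition~\ref{prop:label}. Part (iii) relies on a covering lemma.

\begin{lem}\label{lem:cover}
Consider a connected graph with edge lengths in $\{0,1\}$ and $t$ terminals, and let $r\in[t]$. Suppose that for every node $v$ there is $a\in[r]$ such that at least $a$ terminals are within distance $3a$ of $v$. Then there are at most $12t/r$ nodes such that every node is within distance $8r$ of one of them.
\end{lem}

\begin{proof}
If some node has all nodes within distance $r$, that node suffices. Otherwise, fix any node $u$. For each $j\in\{0,\dots,r\}$ there is a node at distance exactly $j$ from $u$. Let $a_j$ be the number that the hypothesis provides for it. The interval $I_j:=[j-3a_j,j+3a_j]$ then contains $\dist(u,s)$ for at least $a_j$ terminals $s$, all of which are within distance $4r$ of $u$.

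The intervals $I_j$ cover $[0,r]$. Take a minimal subcover. No real number lies in three of its members, since of three intervals with a common point one is contained in the union of the other two. Summing over the subcover, we get
\[
r\le\sum 6a_j\le12\cdot|\{s\in T\mid\dist(u,s)\le4r\}|.
\]
So every ball of radius $4r$ contains at least $r/12$ terminals. Now take a maximal set of nodes with pairwise distances larger than $8r$. The balls of radius $4r$ around them are disjoint, so there are at most $12t/r$ of them. By maximality, every node is within distance $8r$ of the set.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:label}]
For a node $v$ of $D-X$, let $R(v)$ be the set of terminals from which $v$ can be reached in $D-X$. For all other nodes of $G$, let $R(v):=\emptyset$. Call $v$ \emph{reached} if $R(v)\ne\emptyset$. In each case below, $x(v)$ is a monotone function of $R(v)$ that is $\zerovec$ when $R(v)=\emptyset$. Hence $x$ does not decrease along the arcs of $D-X$.

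We first show that
\begin{equation}\label{eq:two}
\text{every node of $G$ is within distance $2$ of a reached node.}
\end{equation}
Let $v\in X$. By minimality, some demand is joined by a directed path that meets $X$ only in $v$. The predecessor of $v$ on this path is reached, so $v$ is within distance $1$ of a reached node. If $v\notin X$ is not reached, follow a path in $G$ from $v$ to $T$ up to the first node that is reached or in $X$. Only the last edge traversed can be active. This proves~\eqref{eq:two}.

(i) Put $x(v):=(j,t-j)$ if $R(v)=\{s_j\}$, and $x(v):=(t,t)$ if $|R(v)|\ge2$. The vectors $(j,t-j)$ are pairwise incomparable, so $b$ is a profile. As $X$ is a multiway cut, $R(s_j)=\{s_j\}$, so $x$ agrees with $b$ on $T$. Along a directed path in $D-X$ that starts at a terminal, $x$ changes at most once. By~\eqref{eq:two}, all nodes are within distance $3$ of $T$.

(ii) Put $x(v):=\max\{b(s)\mid s\in R(v)\}$ for reached $v$. As $X$ is a linear cut, $x$ agrees with $b$ on $T$. If $s$ attains the maximum, then $x$ is constant along every directed $s$--$v$ path in $D-X$. By~\eqref{eq:two}, all nodes are within distance $2$ of $T$.

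(iii) Let $x(v)\in\{0,1\}^T$ be the characteristic vector of
\[
\Lambda(v):=\{s'\in T\mid(s,s')\in H\text{ for some }s\in R(v)\},
\]
and let $b$ be the restriction of $x$ to $T$. For $(s,s')\in H$ we have $s'\in\Lambda(s)$, and $s'\notin\Lambda(s')$ because $X$ is a multicut. So $b$ is a profile.

Let $s\in R(v)$, and let $\Lambda_0\subsetneq\dots\subsetneq\Lambda_k$ be the values of $\Lambda$ along a directed $s$--$v$ path in $D-X$. For $i\in[k]$ pick $s'_i\in\Lambda_i\setminus\Lambda_{i-1}$, a node $u_i$ of the path with $\Lambda(u_i)=\Lambda_i$, and $s_i\in R(u_i)\subseteq R(v)$ with $(s_i,s'_i)\in H$. If $i<j$, then $s'_j\notin\Lambda_i$, and so $(s_i,s'_j)\notin H$. These demands form a ladder, and therefore $k\le a:=\min\{r,|R(v)|\}$. Thus every reached node $v$ has at least $a\ge 1$ terminals within distance $a$. By~\eqref{eq:two} and $a+2\le3a$, Lemma~\ref{lem:cover} applies.
\end{proof}

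\section{Paying for errors in homology}\label{sec:round}

Here we turn a feasible edge vector into a multicut. The vector places every node at an integer level, and each terminal $s$ lies $q_s$ periods of length $m$ above its intended level. If the sink of a demand is lifted relative to its source, the demand may be left uncut, but then the penalty in~\eqref{eq:gamma} buys a cut for it. If the source is lifted relative to the sink, the penalty is negative. In that case, however, the vector has paid for many cuts between them that we do not need.

\begin{proof}[Proof of Proposition~\ref{prop:round}]
We write $\mu_v$ and $q_s$ for $\mu_v(y)$ and $q_s(y)$.

\smallskip
\emph{Levels.} Let $e,e'$ be consecutive edges around a node $v\in W$. They bound a triangle whose third edge has no end in $W$. By (A1) and (F1), $|y_0(e)|=|y_0(e')|$. Hence $|y_0(e)|=\mu_v$ for all edges $e$ at $v$.

By (F1), (F2) and Lemma~\ref{lem:potential}, $y_\Sigma$ has a potential $\ell:V\to\Z$. We normalize it by $\ell(s_0)=|b(s_0)|$, so that
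\begin{equation}\label{eq:level}
\ell(s)=mq_s+|b(s)|\in[mq_s,\,mq_s+L]\qquad\text{for all }s\in T.
\end{equation}
By (F1), (F3) and Lemma~\ref{lem:potential} with $\Gamma=\Z_m$, every path $P$ from a terminal $s$ to a terminal $s'$ satisfies
\begin{equation}\label{eq:mod}
\omega_P(y_i)\equiv b_i(s')-b_i(s)\pmod m\qquad\text{for all }i\in[d].
\end{equation}

\smallskip
\emph{Thresholds.} A \emph{threshold} is a number $\theta\in\Z+\frac12$. Put
\[
X_\theta:=\{v\in W\mid|\ell(v)-\theta|<L\mu_v\}.
\]
We claim that
\begin{equation}\label{eq:descent}
\text{$X_\theta$ meets every directed path from a level above $\theta$ to a level below $\theta$.}
\end{equation}
Indeed, such a path has an arc $e=(u,u')$ with $\ell(u)>\theta>\ell(u')$. Summing (A2) over $i$ gives $\ell(u)-\ell(u')\le L|y_0(e)|$. So $e$ has an end $v\in W$, and $|\ell(v)-\theta|<\ell(u)-\ell(u')\le L\mu_v$.

Call a threshold \emph{near} if its distance to $m\Z$ is less than $L+1$, and \emph{far} if this distance exceeds $3L+1$. Define
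\[
X':=\bigcup_{\theta\text{ near}}X_\theta,\qquad X:=X'\cup\bigcup_{(s,s')\in H,\ q_s<q_{s'}}Z(s,s').
\]
Both sets can be computed in polynomial time.

\smallskip
\emph{$X$ is a multicut.} Suppose that $P$ is a directed $s$--$s'$ path in $D-X$ with $(s,s')\in H$. Since $P$ meets $Z(s,s')$, we have $q_{s'}\le q_s$. The threshold $mq_s-\frac12$ is near, so by~\eqref{eq:descent} all nodes of $P$ have level at least $mq_s$. With~\eqref{eq:level} and $L<m$, this gives $q_{s'}=q_s$. The threshold $mq_s+L+\frac12$ is also near, and $P$ ends below it. So all levels on $P$ lie in $[mq_s,mq_s+L]$.

If a node $v\in W$ on $P$ had $\mu_v\ge1$, it would belong to $X_\theta$ for the near threshold $\theta=\ell(v)+\frac12$. Hence $y_0$ vanishes on $P$, and (A2) gives $\omega_P(y_i)\ge0$ for all $i\in[d]$. These numbers add up to $\ell(s')-\ell(s)\le L$, so each lies in $[0,L]$. The right-hand side of~\eqref{eq:mod} lies in $[-B,B]$, and $m>L+B$. Therefore~\eqref{eq:mod} holds with equality, and $b(s)\le b(s')$. This contradicts the definition of a profile.

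\smallskip
\emph{The cost of $X$.} Consider the surplus
\[
\sigma:=\sum_{v\in W}c(v)\mu_v-c(X').
\]
For $v\in W$, let $\nu_v$ be the number of far thresholds $\theta$ with $v\in X_\theta$. Clearly $\nu_v\le2L\mu_v$. We claim that
\begin{equation}\label{eq:nu}
\nu_v\le4L\bigl(\mu_v-\chi^{X'}(v)\bigr).
\end{equation}
This is immediate if $v\notin X'$ or $\mu_v\ge2$. In the remaining case $v\in X'$ and $\mu_v=1$. Then any two thresholds $\theta$ with $v\in X_\theta$ differ by less than $2L$, and one of them is near. So none is far, and $\nu_v=0$. Multiplying~\eqref{eq:nu} by $c(v)$ and summing, we obtain
\begin{equation}\label{eq:far}
\sum_{\theta\text{ far}}c(X_\theta)\le4L\sigma.
\end{equation}
In particular, $\sigma\ge0$.

Let $(s,s')\in H$ with $q_s>q_{s'}$. Between two consecutive multiples of $m$ there are $m-(6L+2)\ge m/2$ far thresholds, as $m\ge32L$. By~\eqref{eq:level}, every far threshold $\theta$ between $mq_{s'}$ and $mq_s$ satisfies $\ell(s')<\theta<\ell(s)$. By~\eqref{eq:descent}, it then satisfies $c(X_\theta)\ge\lambda(s,s')$. Now~\eqref{eq:far} yields
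\[
(q_s-q_{s'})\,\lambda(s,s')\le\frac{8L\sigma}{m}=\frac{\sigma}{t^2}.
\]
There are fewer than $t^2$ demands, so the negative terms of the second sum in~\eqref{eq:gamma} add up to at least $-\sigma$. Since the $q_s$ are integers, each demand with $q_s<q_{s'}$ contributes at least $\lambda(s,s')$. We conclude that
\[
\gamma(y)\ge c(X')+\sigma+\sum_{(s,s')\in H,\ q_s<q_{s'}}\lambda(s,s')-\sigma\ge c(X).\qedhere
\]
\end{proof}

\section{Decomposing a shallow labeling}\label{sec:decomp}

A \emph{hierarchy} on a finite set is a rooted binary tree whose leaves are the elements of the set. Its \emph{clusters} are the sets of leaves below the nodes of the tree. In the next proof we separate a Voronoi diagram, an idea used by Marx and Pilipczuk~\cite{MP} for facility location.

\begin{lem}\label{lem:decomp}
There is an absolute constant $\beta$ with the following property. Let $y^*$ be the edge vector of an $(h,\rho)$-shallow labeling, and let $\kappa=\rho\sqrt{(g+1)(g+h)}$. Then there is a hierarchy on $E$ such that, for each cluster $E'$, at most $\beta\kappa$ faces $f$ satisfy $\omega_f(y^*|_{E'})\ne\zerovec$. Here $y^*|_{E'}$ agrees with $y^*$ on $E'$ and is zero elsewhere.
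\end{lem}

\begin{proof}
We may assume that exactly $h$ nodes witness shallowness. Let $K$ be a shortest path forest rooted at these nodes, where active edges have length $1$ and all other edges have length $0$. Every path in $K$ from a node to its root contains at most $\rho$ active edges.

The graph $K^*$ has maximum degree at most $3$ and is embedded in the same surface as $G$. Repeatedly delete nodes of degree $1$ and suppress nodes of degree $2$. By Lemma~\ref{lem:cotree}, what remains is a single node (possibly with a loop) or a cubic multigraph with $2(g+h-2)$ nodes. Undoing these operations keeps the treewidth at most the maximum of $2$ and its previous value. By Theorem~\ref{thm:tw}, $K^*$ has a tree decomposition with bags of size at most $p=O(\sqrt{(g+1)(g+h)})$.

After duplicating bags, we may assume that the tree is rooted and binary, and that each face is assigned to its own leaf, whose bag contains it. For a tree node $\tau$, let $F_\tau$ be the set of faces assigned to leaves below $\tau$. Every edge of $K^*$ leaving $F_\tau$ has an end in the bag of $\tau$. Hence $\partial F_\tau$ contains at most $3p$ edges outside $K$.

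Let $e$ be an edge of $K$ in $\partial F_\tau$, and let $U$ be the node set of the subtree of $K$ below $e$. The cut $\delta(U)$ meets $\partial F_\tau$ in an even number of edges and meets $K$ only in $e$. So some edge of $\partial F_\tau$ outside $K$ has an end in $U$, and $e$ lies on the path from that end to its root. Thus $\partial F_\tau$ is covered by $3p$ edges and $6p$ such paths. It therefore contains at most $3p+6p\rho\le9p\rho$ active edges.

Assign each edge of $G$ to one of its two faces, and let $E_\tau$ be the set of edges assigned to faces in $F_\tau$. Let $f$ be a face that is not incident to any active edge of $\partial F_\tau$. If $f\in F_\tau$, then all its active edges are in $E_\tau$. If $f\notin F_\tau$, then none of them is. Since $\omega_f(y^*)=\zerovec$, in both cases $\omega_f(y^*|_{E_\tau})=\zerovec$. So this equation fails for at most $18p\rho$ faces.

Finally, replace each leaf by a binary tree on the at most three edges assigned to its face, delete branches without edges, and suppress tree nodes with one child. Every cluster of the resulting hierarchy is of the form $E_\tau$ or has at most three edges, and in the latter case it touches at most six faces.
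\end{proof}

\section{Solving Problem~\ref{prob:circ} in a cover hypergraph}\label{sec:cover}

A path in the cover graph of~\cite{CFHJW} records two endpoints and a homology class. We allow $\beta\kappa$ endpoints, and we combine two partial solutions at a time, as in dynamic programs for Steiner trees and networks~\cite{DW,FM}.

\begin{defn}
The \emph{state} $\Phi(y)$ of an edge vector $y$ consists of the vectors $\omega_f(y)$ for $f\in F$, the integers $\omega_{C_j}(y_\Sigma)$ for $j\in[g]$, and the residues of $\omega_{C_j}(y_i)$ and $\omega_{P_s}(y_i)$ modulo $m$ for $i\in[d]$, $j\in[g]$, $s\in T$. A state is \emph{small} if at most $\beta\kappa$ of its vectors are non-zero, these have entries in $[-3B,3B]$, and its $g$ integers lie in $[-L|E|,L|E|]$.
\end{defn}

The map $\Phi$ is additive. Conditions (F1)--(F3) say that $\Phi(y)$ equals one particular state, which we denote by $\phi^*$. The number of small states is at most
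\[
\bigl(|F|\,(6B+1)^{d+1}+1\bigr)^{\beta\kappa}\cdot(2L|E|+1)^g\cdot m^{d(g+t)}.
\]
Since $g\le\kappa$, $L\le t^2$, $m\le8t^4$ and $t\le n$, this is bounded by~\eqref{eq:time}.

\begin{defn}
An edge vector is \emph{$1$-derivable} if it is admissible, is non-zero on at most one edge, has entries in $[-B,B]$, and has a small state. For $j\ge2$, it is \emph{$j$-derivable} if it has a small state and is the sum of a $j_1$-derivable and a $j_2$-derivable vector with $j_1+j_2=j$. Let $\Y$ be the set of $|E|$-derivable vectors with state $\phi^*$.
\end{defn}

\begin{lem}\label{lem:Y}
All vectors in $\Y$ are feasible, and $\Y$ contains the edge vector $y^*$ of every $(h,\rho)$-shallow $b$-labeling.
\end{lem}

\begin{proof}
The first claim holds because sums of admissible vectors are admissible. For the second, take the hierarchy of Lemma~\ref{lem:decomp}. For each cluster $E'$, the vector $y^*|_{E'}$ is admissible and has entries in $[-B,B]$, and so its state is small. By induction from the leaves, it is $|E'|$-derivable. At the root we obtain $y^*\in\Y$.
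\end{proof}

The \emph{cover hypergraph} has a node $(j,\phi)$ for each $j\in[|E|]$ and each state $\phi$ of a $j$-derivable vector. It has two kinds of hyperarcs. Each $1$-derivable vector $y$ gives a hyperarc with no tail and with head $(1,\Phi(y))$. Any two nodes $(j_1,\phi_1)$ and $(j_2,\phi_2)$, possibly equal, are the tails of a hyperarc with head $(j_1+j_2,\phi_1+\phi_2)$, provided that $j_1+j_2\le|E|$ and $\phi_1+\phi_2$ is small. The hypergraph can be built in order of increasing $j$ within time~\eqref{eq:time}.

\begin{proof}[Proof of Proposition~\ref{prop:solve}]
For each node $(j,\phi)$, in order of increasing $j$, we compute a $j$-derivable vector with state $\phi$ that minimizes $\gamma$. For $j=1$ we enumerate. For $j\ge2$ we try all hyperarcs with head $(j,\phi)$, add the vectors stored at the two tails, and keep a best sum. This is correct because $\gamma(y+y')=\gamma(y)+\gamma(y')-\gamma(\zerovec)$. All stored entries are at most $B|E|$ in absolute value. If $(|E|,\phi^*)$ is a node, we return its vector, which solves Problem~\ref{prob:circ} by Lemma~\ref{lem:Y}. Otherwise no shallow labeling exists.
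\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:ladder} and~\ref{thm:linear}]
We may assume that the instance is standard. As costs are non-negative, some optimal multicut is inclusion-wise minimal.

For multiway cuts and linear cuts, we solve Problem~\ref{prob:circ} with the parameters of Proposition~\ref{prop:label}(i) or~(ii) and apply Proposition~\ref{prop:round}. The result is an optimal cut. Here $d\le2$, $B=t\le n$ and $\kappa=O(\sqrt{(g+1)(g+t)})$, so~\eqref{eq:time} becomes $t^{O(t)}n^{O(\sqrt{(g+1)(g+t)})}$.

For Theorem~\ref{thm:ladder}, we compute $r$ by enumeration and do the same for each of the at most $2^{t^2}$ profiles in Proposition~\ref{prop:label}(iii). We return the cheapest multicut found. Now $d=t$, $B=1$ and
\[
\kappa=O\bigl(r\sqrt{(g+1)(g+t/r)}\bigr)=O\bigl(gr+\sqrt{(g+1)rt}\bigr).
\]
In particular $\kappa=O((g+1)t)$, and~\eqref{eq:time} gives the stated bound.

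It remains to treat symmetric multicuts. Call a ranking $b:T\to[t]$ \emph{proper} if the two terminals of each given pair have different ranks. Every linear cut for a proper ranking is a symmetric multicut. Conversely, let $X$ be a symmetric multicut. Number the strong components of $D-X$ that contain terminals according to a topological order. This defines a proper ranking for which $X$ is a linear cut. So it suffices to solve at most $t^t$ linear cut problems.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

We prove Theorem~\ref{thm:lower} by a reduction from the clique problem. Under ETH, there is $\varepsilon>0$ such that for every sufficiently large fixed $k$, no algorithm decides in time $O(N^{\varepsilon k})$ whether a graph with $N$ nodes has a $k$-clique~\cite{IPZ,CHKX}. (To obtain this form, split the nodes of a $3$-coloring instance into $k$ equal parts, and join the proper colorings of different parts when they are consistent.)

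Using complementary costs on opposite sides of a grid to force straight lines is an idea from the lower bound for directed Steiner networks in~\cite{CFHM}. We apply it to cuts, and we fold the grid to keep ladders short.

\subsection{The construction}

Let $k=qz$ with positive integers $q,z$, and let $\Gamma$ be a graph with $N$ nodes. Put $S:=qN$, $M:=kN=zS$ and $\Delta:=2kM$. The \emph{height} of $i\in\{0,\dots,M\}$ is its distance to the nearest multiple of $2S$. A \emph{step} is a pair $a=\{i-1,i\}$ with $i\in[M]$. We write $a^-$ and $a^+$ for its lower and higher element with respect to height, and $\eta(a)\in[S]$ for the height of $a^+$.

Split the $M$ steps into $k$ \emph{groups} of $N$ consecutive steps, and also into $z$ \emph{blocks} of $S$ consecutive steps. The height is monotone along each group or block $I$, and we write $I^-$ and $I^+$ for its lowest and highest point. Identify the steps of each group with the nodes of $\Gamma$. Two steps are \emph{compatible} if they are equal, or if they lie in different groups and correspond to adjacent nodes of $\Gamma$.

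The digraph $D$ has node set $\{0,\dots,M\}^2$, and all nodes have infinite cost. Its arcs are the following, where \emph{mirroring} means exchanging the two coordinates.
\begin{itemize}
\item \emph{Downhill arcs} of infinite cost: $(a^+,j)\to(a^-,j)$ for every step $a$ and every $j$, and their mirror images.
\item \emph{Heavy arcs}: for every step $a$ and block $J$, an arc $(a^-,J^-)\to(a^+,J^-)$ of cost $\Delta\eta(a)$ and an arc $(a^-,J^+)\to(a^+,J^+)$ of cost $\Delta(S+1-\eta(a))$, and their mirror images. These arcs \emph{belong to} $J$. Consecutive blocks give rise to parallel arcs.
\item \emph{Light arcs} of cost $1$: for every ordered pair of steps $(a,a')$, the arc $(a^-,a'^-)\to(a^+,a'^+)$ if they are compatible, and otherwise both arcs between $(a^-,a'^+)$ and $(a^+,a'^-)$.
\end{itemize}
Only one diagonal of each grid square is used, so $D$ is planar.

For every group $I$ and block $J$, the pair $\bigl((I^-,J^+),(I^+,J^-)\bigr)$ and its mirror image are \emph{short demands}. The terminals are the ends of the short demands, so there are at most $4kz=4qz^2$ of them. In addition, every ordered pair of terminals at $\ell_\infty$-distance at least $3S$ is a \emph{long demand}.

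Each terminal has one coordinate in $S\Z$ and the other in $N\Z$. Hence at most $2\cdot6\cdot6q=72q$ terminals are at $\ell_\infty$-distance less than $3S$ from a given one. In a ladder of length $r$, the distinct terminals $s_1,\dots,s_{r-1}$ are all that close to $s'_r$. So the ladder number is at most $73q$.

\subsection{Correctness}

\begin{lem}\label{lem:clique}
$\Gamma$ has a $k$-clique if and only if $D$ has a multicut of cost at most
\[
c^*:=2kz\Delta(S+1)+2kM-k^2.
\]
\end{lem}

\begin{proof}
For a step $a$, let $A_a$ be the set of arcs along which the first coordinate changes from $a^-$ to $a^+$. Define $A'_a$ in the same way for the second coordinate. Each of these sets consists of heavy arcs of total cost $z\Delta(S+1)$ and of $M$ light arcs. The sets $A_a$ and $A'_{a'}$ share one light arc if $a$ and $a'$ are compatible, and are disjoint otherwise.

Choose steps $a_I,a'_I$ in each group $I$, and let $A:=\bigcup_I(A_{a_I}\cup A'_{a'_I})$. The cost of $A$ is $2kz\Delta(S+1)+2kM$ minus the number of compatible pairs $(a_I,a'_{I'})$. It is thus at most $c^*$ exactly when $a_I=a'_I$ for all $I$ and these steps correspond to a $k$-clique of $\Gamma$.

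Every such set $A$ is a multicut. Indeed, along a directed path in $D-A$, neither coordinate can traverse a whole group upwards. This takes care of the short demands. A coordinate that changes by at least $3S$ traverses two consecutive blocks, one of them upwards. This takes care of the long demands.

It remains to show that every multicut $X$ with $c(X)\le c^*$ contains a set of the form $A$. Fix a group $I$ and a block $J$, and let $U$ be the set of nodes reachable from $(I^-,J^+)$ in $D-X$. It is closed under downhill arcs and misses $(I^+,J^-)$. So for $j\in\{J^-,J^+\}$ it contains $(I^-,j)$ and misses $(I^+,j)$. Hence there are unique steps $a,\tilde a$ in $I$ such that
\[
(a^-,J^+)\in U,\quad(a^+,J^+)\notin U,\qquad(\tilde a^-,J^-)\in U,\quad(\tilde a^+,J^-)\notin U.
\]
As $(a^-,J^-)\in U$, we have $\eta(\tilde a)\ge\eta(a)$. The two corresponding heavy arcs that belong to $J$ are in $X$, and together they cost $\Delta(S+1+\eta(\tilde a)-\eta(a))$.

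Over all $I$ and $J$ and both coordinates, this gives $2kz$ disjoint pairs of heavy arcs in $X$. Since $c^*<2kz\Delta(S+1)+\Delta$, we must have $a=\tilde a$ every time, and $X$ contains no further heavy arc.

Consequently, $(a^-,j)\in U$ and $(a^+,j)\notin U$ for all $j$ between $J^-$ and $J^+$, ends included. So $X$ contains all arcs of $A_a$ in this range. Among them is a heavy arc belonging to each block adjacent to $J$. As $X$ has no further heavy arcs, the adjacent blocks yield the same step $a$. Thus $a=:a_I$ does not depend on $J$, and $A_{a_I}\subseteq X$. The same argument for the second coordinate gives $a'_I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given $t\ge r\ge r_0\ge73$, let $q:=\lfloor r/73\rfloor$ and $z:=\lfloor\sqrt{t/(4q)}\rfloor$. Both are positive, and $k=qz\ge\sqrt{qt}/4\ge\sqrt{rt}/50$. The instance above has at most $t$ terminals, ladder number at most $r$, and size $n=O(N^2)$ for fixed $k$. Set $\alpha:=\varepsilon/100$. If $r_0$ is large enough, then by Lemma~\ref{lem:clique} an algorithm with running time $O(n^{\alpha\sqrt{rt}})$ decides the $k$-clique problem in time $O(N^{\varepsilon k})$, contradicting ETH.
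\end{proof}

\section{An extended formulation for the dominant}\label{sec:ef}

We finish with the proof of Theorem~\ref{thm:ef}. The dominant of a disconnected instance is the product of the dominants of its components, so we may assume that the instance is standard. We use the parameters of Proposition~\ref{prop:label}(i). The set $\Y$ depends on $W$ but not on the costs of its nodes, and it is non-empty by Lemma~\ref{lem:Y}.

The first step is the usual translation of a dynamic program into a linear program~\cite{MRC}.

\begin{lem}\label{lem:hyperflow}
The polytope $\conv(\Y)$ has an extended formulation with one inequality for each hyperarc of the cover hypergraph.
\end{lem}

\begin{proof}
Introduce a variable $\xi\ge0$ for each hyperarc. At each node, require that the sum of $\xi$ over the hyperarcs with this head, minus the sum over the hyperarcs with this tail (counted with multiplicity), is $1$ for the node $(|E|,\phi^*)$ and $0$ for all others. Let $y(\xi)$ be the combination of the $1$-derivable vectors with the coefficients given by their hyperarcs. Counting how often each hyperarc is used in a derivation shows that every vector of $\Y$ is of the form $y(\xi)$.

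Conversely, let $\psi$ be any linear function. For a node $(j,\phi)$, let $\pi(j,\phi)$ be the minimum of $\psi$ over the $j$-derivable vectors with state $\phi$. For a hyperarc with two tails, $\pi$ of the head is at most the sum of $\pi$ over the tails. For the hyperarc of a $1$-derivable vector $y$, $\pi$ of the head is at most $\psi(y)$. Multiplying these inequalities by $\xi$ and adding them gives
\[
\min_{y\in\Y}\psi(y)=\pi(|E|,\phi^*)\le\psi(y(\xi)).
\]
Hence $y(\xi)\in\conv(\Y)$.
\end{proof}

The penalty in~\eqref{eq:gamma} depends on the costs. We can dispense with it by asking that the errors $q_s$ vanish on average.

\begin{proof}[Proof of Theorem~\ref{thm:ef}]
Let
\[
Q:=\bigl\{\mu(y)\bigm| y\in\conv(\Y),\ q_s(y)=0\text{ for all }s\in T\bigr\}+\R^W_{\ge0}.
\]
As $\mu$ is linear and each $q_s$ is affine, Lemma~\ref{lem:hyperflow} gives an extended formulation of the required size for $Q$. We show that $Q$ is the multiway cut dominant.

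If $X$ is a minimal multiway cut, then by Proposition~\ref{prop:label}(i) and Lemma~\ref{lem:Y} there is $y^*\in\Y$ with $\mu(y^*)=\chi^X$ and $q_s(y^*)=0$ for all $s$. So $Q$ contains the dominant.

For the reverse inclusion, let $c\in\Q^W_{\ge0}$, and let $\mathrm{OPT}(c)$ be the minimum cost of a multiway cut. By Proposition~\ref{prop:round}, the function $\gamma$ defined by $c$ is at least $\mathrm{OPT}(c)$ on $\Y$. Being affine, it is at least $\mathrm{OPT}(c)$ on $\conv(\Y)$. Where all $q_s$ vanish, $\gamma(y)=c^\intercal\mu(y)$. Thus every point $u\in Q$ satisfies $c^\intercal u\ge\mathrm{OPT}(c)$. These inequalities, over all $c\in\Q^W_{\ge0}$, describe the dominant.
\end{proof}

\end{document}
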